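\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fn}{\mathfrak n}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathbb K}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\tk}{\tilde\kappa}
\newcommand{\bt}{\boxtimes}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Tilt}{Tilt}
\DeclareMathOperator{\Proj}{Proj}

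\title{The Kazhdan--Lusztig correspondence at every noncritical level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the fusion tensor category of an affine Lie algebra in terms of Lusztig's quantum group, for every simple Lie algebra and every noncritical level. At negative level we prove the Kazhdan--Lusztig equivalence with no restriction on the type or on the root of unity. At positive level we show that the projective modules form a braided category equivalent to that of quantum tilting modules. It follows that at every positive rational shifted level, admissible or not, the ordinary modules of the simple affine vertex algebra form the semisimplification of the tilting category. It also follows that the chiral differential operators on the group correspond, as an algebra, to the quantum coordinate algebra. This proves a strong form of a conjecture of M.~Zhu.
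\end{abstract}

\maketitle

\section{Introduction}

Let $\g$ be a simple complex Lie algebra with simply connected group $G$, weight lattice $P$ and lacing number $r$. Normalize the invariant form so that long roots have squared length $2$. For a level $k\ne-h^\vee$ put
\[
\kappa=k+h^\vee,\qquad q=e^{\pi i/(r\kappa)}.
\]
Let $\cO_\kappa$ be the category of finitely generated $\hat\g$-modules of level $k$ on which the action of $\g[t]$ integrates to $G[[t]]$. It contains the Weyl modules $\Delta_\kappa(\lambda)$, $\lambda\in P^+$, and their simple quotients $L_\kappa(\lambda)$. It is braided monoidal under the fusion product $\bt$, which is defined by a universal intertwining operator $\cY$ (see \S2).

Let $\Rep U_q$ be the category of finite-dimensional $P$-graded modules over Lusztig's quantum group with divided powers \cite{Lu1}. It is braided by the $R$-matrix with Cartan part $e^{\pi i(\nu,\nu')/\kappa}$. Write $\Delta_q(\lambda)$, $\nabla_q(\lambda)$ and $T_q(\lambda)$ for the Weyl, dual Weyl and indecomposable tilting modules.

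For irrational $\kappa$, Zhu \cite{Z1} showed that the vertex algebra $\cD$ of chiral differential operators on $G$ is $\bigoplus_\lambda\Delta_\kappa(\lambda)\otimes\Delta_{-\kappa}(\lambda^*)$, where $\lambda^*=-w_0\lambda$. Its vertex operators are obtained by pairing intertwining operators at the two levels. Zhu conjectured that at noncritical integral levels $\cD$ corresponds to the regular bimodule of the quantum group at a root of unity. One of the two shifted levels is then positive, and so lies outside the range of the Kazhdan--Lusztig theorem. We establish the correspondence with quantum groups at all noncritical levels and deduce the conjecture.

\subsection{Results}
In all four theorems $\g$ is arbitrary.

\begin{main}\label{A}
For every $\kappa\in\C\setminus\Q_{\ge0}$ there is a braided tensor equivalence $F_\kappa:\cO_\kappa\to\Rep U_q$ sending $\Delta_\kappa(\lambda)$ to $\Delta_q(\lambda)$.
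\end{main}

\begin{main}\label{B}
For every $\kappa\in\Q_{>0}$ there is an exact, essentially surjective, braided monoidal functor $F_\kappa:\cO_\kappa\to\Rep U_q$ with the following properties.
\begin{enumerate}
\item It sends $\Delta_\kappa(\lambda)$ to $\nabla_q(\lambda)$ and restricts to an equivalence between $\Delta$-filtered $\hat\g$-modules and $\nabla$-filtered $U_q$-modules.
\item It restricts to a braided equivalence $\Proj\cO_\kappa\simeq\Tilt U_q$.
\end{enumerate}
Moreover $\cO_\kappa$ has enough projectives, and they are exactly its rigid objects.
\end{main}

Since $\bt$ is right exact, (2) determines the braided category $\cO_\kappa$ completely.

Let $L_k(\g)$ be the simple affine vertex algebra, and let $\cO(L_k(\g))\subset\cO_\kappa$ be the full subcategory of $L_k(\g)$-modules. These are the finitely generated grading-restricted generalized $L_k(\g)$-modules. Let $\overline{\Tilt}\,U_q$ be the quotient of $\Tilt U_q$ by the negligible morphisms.

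\begin{main}\label{C}
For every $\kappa\in\Q_{>0}$ there is a braided tensor equivalence
\[
\cO(L_k(\g))\simeq\overline{\Tilt}\,U_q .
\]
In particular $\cO(L_k(\g))$ is semisimple and rigid. The module $L_\kappa(\lambda)$ is an $L_k(\g)$-module if and only if $T_q(\lambda)$ has nonzero quantum dimension, and it then corresponds to $T_q(\lambda)$.
\end{main}

For example, take $\g=\mathfrak{sl}_n$ and $\kappa=p/u$ in lowest terms. The fundamental modules are tilting, and their quantum dimensions are $q$-binomial coefficients. So $L_\kappa(\omega_j)$ is an $L_k(\g)$-module exactly when $(j\bmod p)\le(n\bmod p)$.

Now let $\cD$ have shifted levels $\kappa\in\Q_{>0}$ and $-\kappa$. For $M\in\cO_{-\kappa}$ put $M^\dagger=\Hom_{\hat\g}(M,\cD)$. The other action on $\cD$ makes this a module of shifted level $\kappa$.

\begin{main}\label{D}
Evaluation induces an isomorphism of $\hat\g\oplus\hat\g$-modules
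\[
\int^{M\in\Tilt\cO_{-\kappa}}M^\dagger\otimes M\ \cong\ \cD .
\]
For $\Delta$-filtered $M,N$ there are natural isomorphisms $\theta:M^\dagger\bt N^\dagger\to(M\bt N)^\dagger$ such that the vertex operators of $\cD$ are
\begin{equation}\label{vertex}
Y\big(a(m),z\big)\,b(n)=\theta\big(\cY(a,z)b\big)\big(\cY(m,z)n\big).
\end{equation}
The functor $F_\kappa\otimes F_{-\kappa}$ carries $\cD$, with this multiplication, to the quantum coordinate algebra $\C_q[G]$.
\end{main}

\subsection{Previous results, and what is new}
\emph{Negative level.} Kazhdan and Lusztig \cite{KL} proved Theorem~\ref{A} for simply laced $\g$, with restrictions on the numerator of a rational $\kappa$ that they needed for rigidity. For irrational $\kappa$ see also \cite{NT}. Etingof and Penneys \cite{EP} weakened the restrictions, and McRae \cite{Mc} recently proved that $\cO_\kappa$ is rigid for all $\g$ and all $\kappa\notin\Q_{\ge0}$. For non-simply laced $\g$, Lusztig \cite{Lu2} stated the equivalence when the numerator exceeds an unspecified constant. Liu and Wang \cite{LW} therefore take it as a hypothesis in these types, and announce a proof at the levels opposite to admissible ones. Theorem~\ref{A} covers all types and all numerators by one argument, which does not use the equivalence of \cite{KL}.

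\emph{Positive level.} McRae and Yang \cite{MY} obtained the exact functor and the equivalence (2) for $\mathfrak{sl}_2$, and asked about higher rank. Without tensor structures, the duality between opposite levels is due to Arkhipov and Soergel \cite{Ar,So}. Flake and Gruber \cite{FG} use it to define a monoidal structure at positive level abstractly, from the one at negative level. Theorem~\ref{B} concerns the fusion product itself, and is new in rank greater than one.

\emph{Simple vertex algebras.} Theorem~\ref{C} is Finkelberg's theorem \cite{Fi} at most positive integral levels $k$. At admissible levels it is a conjecture of Creutzig, Huang and Yang \cite{CHY}. Liu and Wang \cite{LW} proved that conjecture in types $A,D,E$, and conditionally in the other types. Semisimplicity and rigidity for all $\kappa\in\Q_{>0}$ are announced in \cite{Mc}. Theorem~\ref{C} proves the conjecture in all types and extends it to all non-admissible positive levels.

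\emph{Chiral differential operators.} The filtrations of $\cD$ conjectured in \cite[\S4]{Z1} were constructed in \cite{Z2}. Theorem~\ref{D} identifies the bimodule and its multiplication, at all nonzero rational $\kappa$.

\subsection{Method and inputs}
We deform the level over a formal disc. Drinfeld's theorem identifies the generic fibre with a quantum group. We then construct a lattice in each generic module and show that it is stable under Lusztig's divided powers. The lattice is built from the Hom spaces that occur in \cite[IV]{KL}. Its properties are deduced from the highest weight structure, and no connection coefficient is ever computed. This is why neither the type nor the order of $q$ matters. We pass to positive level using the vertex algebra structure of $\cD$. The idea of pairing opposite levels comes from \cite{Fi,Z1}.

We use the following facts about quantum groups. Here $\Omega\in\g\otimes\g$ is the Casimir tensor.

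\begin{enumerate}
\item[(Q1)] The \emph{Drinfeld category} consists of the finite-dimensional $\g$-modules. Its braiding is $\mathrm{flip}\circ e^{\pi ix\Omega}$, and its associator is the connection matrix between the normalized solutions at $0$ and $1$ of
\begin{equation}\label{KZ}
\psi'(z)=x\,\psi(z)\Big(\frac{\Omega_{23}}z+\frac{\Omega_{12}}{z-1}\Big).
\end{equation}
Over $\C((x))$ it is braided equivalent to $\Rep U_q$ with $q=e^{\pi ix/r}$, by an equivalence preserving highest weights \cite{Dr}.
\item[(Q2)] For every $q$, $\Rep U_q$ is a highest weight category for the dominance order, with standard objects $\Delta_q(\lambda)$ and costandard objects $\nabla_q(\lambda)$ \cite{An,RH}. In particular every $\nabla$-filtered module is a quotient of a tilting module with $\nabla$-filtered kernel.
\item[(Q3)] If $q^N=1$, then $\Delta_q((N-1)\rho)$ is simple and projective: it is the Steinberg module tensored with a simple Frobenius pullback \cite{An,Ne}. Hence $\Rep U_q$ has enough projectives, and they are tilting. If $q$ is not a root of unity, all Weyl modules are simple.
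\end{enumerate}
The facts we need about $\cD$ are stated in \S5.

\section{Fusion over a formal disc}

In this section $\kappa\neq0$ is arbitrary. The constructions follow \cite{KL,HLZ}. We give them because we need them in a family and for every $\g$.

Put $R=\C[[\eps]]$, $K=\C((\eps))$ and $\tk=\kappa+\eps$. Let $\cC$ be the category of $R\otimes\hat\g$-modules of level $\tk-h^\vee$ that are generated by a finitely generated, $\g[t]$-stable $R$-submodule on which $t\g[t]$ acts nilpotently. The objects killed by $\eps$ form $\cO_\kappa$. We call the torsion-free objects \emph{lattices}. Let $\Delta(\lambda)$ be the Weyl module over $R$, and put $\one=\Delta(0)$. Every object is a quotient of a module induced from some $R\otimes N$, with $N$ a finite-dimensional $G[[t]]$-module. Such an induced module is $\Delta$-filtered.

The Sugawara operator $L_0$ gives a grading $M=\bigoplus_{d\in\C}M_d$. Each $M_d$ is finitely generated over $R$, and $L_0-d$ is nilpotent on $M_d/\eps M_d$. The degrees lie in finitely many sets $d+\mathbb Z_{\ge0}$. Put
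\[
\widehat M=\prod_dM_d,\qquad \fa=t^{-1}\g[t^{-1}],\qquad \overline M=M/\fa M.
\]
An object is $\Delta$-filtered if and only if it is free over $R\otimes U(\fa)$ on homogeneous generators. Indeed, a lowest graded piece of a free module generates a sum of Weyl modules with free quotient. A morphism $M\to N$ of $\Delta$-filtered modules is invertible if and only if $\overline M\to\overline N$ is.

Let $z_1,\dots,z_n\in\C$ be distinct, let $M_1,\dots,M_n\in\cC$, and put $Q=M_1\otimes_R\dots\otimes_RM_n$. Let $\Gamma=\g\otimes\C[t,(t-z_1)^{-1},\dots,(t-z_n)^{-1}]$. It acts projectively on $Q$ by expansion at the $z_i$, and on any $\widehat W$ by expansion at $\infty$. The two cocycles agree by the residue theorem. An \emph{intertwining map} is an $R$-linear, $\Gamma$-equivariant map $Q\to\widehat W$. Let $\fn\subset\Gamma$ be the subalgebra of elements vanishing at $\infty$.

\begin{lemma}\label{fusion}
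There is a universal intertwining map $Q\to\widehat X$ with $X\in\cC$. It induces isomorphisms $Q/\fn^jQ\cong X/\fa^jX$ for all $j$. If graded $R$-submodules $E_i\subset M_i$ surject onto $\overline{M_i}$, then $\bigotimes E_i$ surjects onto $\overline X$.

If $M_i=U(\fa)\otimes E_i$ are $\Delta$-filtered, then $X$ is $\Delta$-filtered and $\bigotimes E_i\cong\overline X$. On $\Delta$-filtered modules, $X$ is exact in each variable.
\end{lemma}

\begin{proof}
Partial fractions give $\fn=\bigoplus_i\fn_i$, where $\fn_i$ acts on $M_i$ as $\fa$ does and does not raise degrees in the other factors. Filter $Q$ by the real part of the total degree. The PBW theorem then shows that $U(\fn)\otimes\bigotimes E_i\to Q$ is surjective, and bijective in the $\Delta$-filtered case.

Let $\Gamma_m$ consist of the elements of order at least $m$ at $\infty$. Since $[\g,\g]=\g$, we have $\Gamma_m\subset\fn^m$ in $U(\fn)$ for $m\ge1$. Induction on $j$ gives $\Gamma_m\fn^jQ\subset\fn^{j+m}Q$ for all $m\in\mathbb Z$, where nonpositive powers of $\fn$ mean $1$. So $\hat\g$ and the Sugawara operator $L_0$ act continuously on $\varprojlim Q/\fn^jQ$.

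On $Q/\fn Q$, the operator $L_0$ is the Casimir divided by $2\tk$. The module $\fn^jQ/\fn^{j+1}Q$ is a quotient of $(\g t^{-1})^{\otimes j}\otimes Q/\fn Q$, so there the eigenvalues are shifted by $j$. Hence the inverse limit is $\widehat X$ for a graded module $X$ with finitely generated graded pieces, and $X/\fa^jX=Q/\fn^jQ$. In particular $X\in\cC$. Any intertwining map $Q\to\widehat W$ extends by continuity to $\widehat X$. The extension commutes with $L_0$, so it comes from a unique morphism $X\to W$.

Finally $U(\fn)/\fn^jU(\fn)\cong U(\fa)/\fa^jU(\fa)$. So $X$ is free when $Q$ is. Exactness holds because short exact sequences of free $R\otimes U(\fn)$-modules split.
\end{proof}

For the points $(1,0)$ write $X=M\bt N$, and denote the universal map by $m\otimes n\mapsto\cY(m,1)n$. By universality $\bt$ is right exact and commutes with reduction modulo $\eps$. As usual \cite{HLZ,Zha},
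\[
\cY(m,z)n=z^{L_0}\,\cY(z^{-L_0}m,1)\,z^{-L_0}n
\]
is a logarithmic intertwining operator. In particular
\begin{equation}\label{der}
\tfrac{d}{dz}\cY(m,z)=\cY(L_{-1}m,z)=[L_{-1},\cY(m,z)].
\end{equation}
The unit for $\bt$ is $\one$. The braiding is defined by $\beta(\cY(m,z)n)=e^{zL_{-1}}\cY(n,e^{\pi i}z)m$.

\begin{prop}\label{assoc}
For $\frac12<z<1$ the series
\begin{equation}\label{series}
\cY(m_1,1)\cY(m_2,z)m_3,\qquad \cY(\cY(m_1,1-z)m_2,z)m_3
\end{equation}
converge absolutely in each degree, modulo each power of $\eps$. A unique isomorphism $M_1\bt(M_2\bt M_3)\to(M_1\bt M_2)\bt M_3$ carries the first to the second. These isomorphisms make $\cC$ braided monoidal. The functor $M\mapsto K\otimes_R\overline M$ is an exact braided monoidal functor to the Drinfeld category over $K$ with $x=1/\tk$. On lattices it becomes fully faithful after inverting $\eps$.
\end{prop}

\begin{proof}
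\emph{The generic fibre.} No two of the elements $(\lambda,\lambda+2\rho)/2\tk$ of $K$ differ by a nonzero integer. So $K\otimes M$ is the Weyl module induced from $K\otimes\overline M$, and is semisimple. This gives exactness and full faithfulness.

For Weyl modules with tops $E_i$, Lemma~\ref{fusion} identifies $\overline{M_1\bt M_2}$ with $E_1\otimes E_2$. We use this as the tensor structure of the functor. For $m_i\in E_i$, the image of $\cY(m_1,z)m_2$ is $z^{x\Omega}(m_1\otimes m_2)$. So $\beta$ becomes $\mathrm{flip}\circ e^{\pi ix\Omega}$. Likewise the images modulo $\fa$ of the series \eqref{series} solve \eqref{KZ}; see \cite[\S2]{Z1}. They are the normalized formal solutions
\[
z^{x\Omega_{23}}(1+O(z)),\qquad (1-z)^{x\Omega_{12}}(1+O(1-z)).
\]

\emph{Convergence.} The $n$-th coefficient of either solution is obtained recursively by inverting an operator $n+x\,\mathrm{ad}\,\Omega_{ij}$. Near $x=1/\kappa$ this is singular for only finitely many $n$, and its inverse is uniformly $O(1/n)$ for large $n$. So after multiplication by a fixed power of $\eps$, the solutions converge locally uniformly and are holomorphic in $\eps$ near $0$. Hence each of their Laurent coefficients in $\eps$ converges.

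Over $K$ all the modules involved, and their contragredients, are sums of Weyl modules. So equivariance expresses every matrix coefficient of \eqref{series} as a $K[z^{\pm1},(1-z)^{-1}]$-linear combination of the ones just considered. This proves convergence for $\Delta$-filtered modules, whose products are lattices. The general case follows by passing to quotients.

\emph{The associator.} Let the $M_i$ be $\Delta$-filtered. Both sums \eqref{series} are intertwining maps for the points $(1,z,0)$. So they give morphisms from the corresponding universal module $X$ to the two iterated products. Let $W$ be either product.

Suppose a functional on $\overline W/\eps\overline W$ kills the image of $X$. By \eqref{der}, differentiating either series in $z$ replaces $m_2$ by $L_{-1}m_2$. So the functional kills the series identically in $z$, and therefore kills each of its terms. The terms span, so the functional is zero. Thus $\overline X\to\overline W$ is a surjection of free $R$-modules of equal rank, and $X\cong W$.

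This gives the associator on $\Delta$-filtered modules. Over $K$ it is the associator of the Drinfeld category. Hence it is independent of $z$ and satisfies the coherence axioms. By naturality and right exactness it descends to all of $\cC$.
\end{proof}

Modulo $\eps$ we obtain the braided structure on $\cO_\kappa$. By its defining properties it is the vertex tensor structure of \cite{HLZ,Zha,Hu}.

\begin{cor}\label{generic}
There are a field $\K\supset K$ and an exact $R$-linear braided monoidal functor $X\mapsto X_\K$ from $\cC$ to modules over the quantum group $U_\K$ with parameter $e^{\pi i/(r\tk)}$. It sends $\Delta(\lambda)$ to the simple module $V(\lambda)$ of highest weight $\lambda$. For lattices $X,Y$,
\[
\K\otimes_R\Hom_\cC(X,Y)=\Hom_{U_\K}(X_\K,Y_\K).
\]
\end{cor}

\begin{proof}
Both categories in (Q1) are defined over the field $\mathcal M$ of meromorphic functions of $x\in\C$. This field embeds in $\C((x))$ by expansion at $0$, and in $K$ by $x=1/\tk$. Let $\K$ be the quotient of $\C((x))\otimes_{\mathcal M}K$ by a maximal ideal. Over $\K$ we may compose the functor of Proposition~\ref{assoc} with the equivalence (Q1).
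\end{proof}

\section{Rigidity at negative level}

In \S\S3--4 we assume $\kappa\notin\Q_{\ge0}$. Write $X'$ for the contragredient of $X$. It is the graded $R$-dual if $X$ is a lattice, and the graded $\C$-dual if $X\in\cO_\kappa$. Put $\nabla(\lambda)=\Delta(\lambda^*)'$ and $\nabla_\kappa(\lambda)=\nabla(\lambda)/\eps$. Let $\iota_\lambda:\Delta(\lambda)\to\nabla(\lambda)$ be a morphism that is bijective on tops.

\begin{lemma}\label{hw}
\begin{enumerate}
\item $\Delta_\kappa(\lambda)$ has finite length, and the composition factors of its radical are $L_\kappa(\nu)$ with $\nu<\lambda$. In particular $\one=\nabla(0)$, and $\Delta_\kappa(0)$ is simple.
\item $\Ext^i_{\cO_\kappa}(\Delta_\kappa(\lambda),\nabla_\kappa(\mu))$ is $\C$ if $i=0$ and $\lambda=\mu$, and is zero otherwise.
\item $\cC$ is abelian, and contragredients of lattices lie in $\cC$.
\item $\Ext^1_\cC(\Delta(\lambda),\nabla(\mu))=0$, and $\Ext^1_\cC(\Delta(\lambda),\Delta(\mu))=0$ unless $\lambda<\mu$.
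\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $L_\kappa(\nu)$ be a subquotient. By \cite{KK}, $\nu+\rho$ is reached from $\lambda+\rho$ by steps $\xi\mapsto\xi-n\alpha$. Here $\alpha$ is a root and $n=\langle\xi,\alpha^\vee\rangle+2m\kappa/(\alpha,\alpha)$ is a positive integer, for some integer $m\ge0$. The hypothesis on $\kappa$ forces $n\le\langle\xi,\alpha^\vee\rangle$. So $\nu+\rho$ lies in the convex hull of the Weyl orbit of $\lambda+\rho$, and $\nu\le\lambda$. The top of $L_\kappa(\nu)$ has a prescribed degree, so its multiplicity is finite, and is one for $\nu=\lambda$.

(2) This is Frobenius reciprocity, since $\nabla_\kappa(\mu)$ is an injective $G[[t]]$-module with simple socle of highest weight $\mu$.

(3) By (1), $M/\eps M$ has finite length for $M\in\cC$. Let $S$ be the finite set of degrees of the tops of its composition factors. The $\eps$-adic filtration shows that every nonzero subquotient of $M$ is nonzero in some degree in $S$. So every submodule is generated in these degrees, and lies in $\cC$. If $X$ is a lattice, then $X'/\eps$ has finite length. Nakayama's lemma in each degree shows that $X'$ is finitely generated.

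(4) The same statements hold in $\cO_\kappa$ by (1) and (2). For an extension of a lattice $X$ by a lattice $Y$, the obstruction to lifting a splitting from $R/\eps^n$ to $R/\eps^{n+1}$ lies in $\Ext^1_{\cO_\kappa}(X/\eps,Y/\eps)$. When this group vanishes, the splittings converge in each degree.
\end{proof}

Since $\one=\nabla(0)$, a morphism $Z\bt X\to\one$ is a $\g$-invariant functional on $\overline{Z\bt X}$. By Lemma~\ref{fusion} this is a pairing of $Z$ and $X$ invariant under $\g\otimes\C[\mathbb P^1\setminus\{0,1\}]$. A M\"obius transformation taking $(1,0)$ to $(\infty,0)$ gives the usual natural isomorphism
\begin{equation}\label{weak}
\Hom(Z\bt X,\one)\cong\Hom(Z,X').
\end{equation}
It holds for lattices and in $\cO_\kappa$, compatibly with reduction. Let $e:X'\bt X\to\one$ correspond to the identity.

The next result is due to McRae \cite{Mc}. We include a short proof, which also rests on the growth argument of Etingof and Penneys \cite{EP}.

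\begin{prop}\label{rigid0}
Every $X\in\cO_\kappa$ is rigid, with dual $X'$ and evaluation $e$. Hence $\bt$ is exact on $\cO_\kappa$.
\end{prop}

\begin{proof}
Let $X\ne0$ and $Y=X'$. Define $e_n:Y^{\bt n}\bt X^{\bt n}\to\one$ by $e_0=1$ and $e_n=e(1\bt e_{n-1}\bt1)$. The braid group $B_n$ acts on $X^{\bt n}$. Let $\sigma_i$ be its generators, and let $T_w$ be the positive lift of $w\in S_n$.

By Lemma~\ref{fusion}, $\dim\Hom(Y^{\bt n}\bt X^{\bt n},\one)\le(\dim\overline X\dim\overline Y)^n$, which is less than $n!$ for large $n$. So the maps $e_n(1\bt T_w)$ are linearly dependent. Choose a $w$ that occurs in a relation, and compose with $1\bt T_w^{-1}$. This gives
\[
\sum_{y\in S_n}c_y\,e_n(1\bt b_y)=0,\qquad b_y=T_{yw}T_w^{-1},\qquad c_1\ne0.
\]
Since $T_{s_iu}=\sigma_i^{\pm1}T_u$ for all $u$, every word for $y$ lifts, with suitable signs, to a word for $b_y$. In particular $b_y\in B_{m-1}\sigma_{m-1}^{\pm1}B_{m-1}$ for $y\in S_m\setminus S_{m-1}$.

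Put $f_m=\sum_{y\in S_m}c_y\,e_m(1\bt b_y)$. Then $f_1\ne0$ and $f_n=0$. Choose $m$ with $f:=f_{m-1}\ne0$ and $f_m=0$. Let $W$ be the source of $f$. As the unit is simple, $f$ is surjective.

Naturality of the braiding with respect to $e$ gives
\[
e_2(1\bt\beta_{X,X}^{\pm1})=(e\bt e)(1_Y\bt\gamma_\pm\bt1_X)=e_2(\beta_{Y,Y}^{\pm1}\bt1),
\]
where $\gamma_\pm:Y\bt X\to X\bt Y$ are the two crossings. For $y\in S_m\setminus S_{m-1}$, use the equality of the outer terms to move the left factor of $b_y$ onto the $Y$'s. Then apply the first equality to $\sigma_{m-1}^{\pm1}$. The relation $f_m=0$ takes the form
\[
e(1_Y\bt f\bt1_X)=(e\bt e)(1_Y\bt c\bt1_X)
\]
for some $c:W\to X\bt Y$. By \eqref{weak}, $e$ is nondegenerate on both sides. Therefore
\begin{equation}\label{zig}
(1_X\bt e)(c\bt1_X)=f\bt1_X,\qquad(e\bt1_Y)(1_Y\bt c)=1_Y\bt f.
\end{equation}
Consequently $f\bt c=(1\bt e\bt1)(c\bt c)=c\bt f$. Restricting to $(\ker f)\bt W$ shows that $c$ kills $\ker f$. So $c=c_0f$ for some $c_0:\one\to X\bt Y$. By \eqref{zig} and the surjectivity of $f$, $c_0$ is a coevaluation.
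\end{proof}

\begin{prop}\label{rigid}
Lattices are closed under $\bt$. Every lattice $X$ is rigid in $\cC$, with dual $X'$. In particular $X\bt-$ is exact, and $\nabla$-filtered lattices are closed under $\bt$.
\end{prop}

\begin{proof}
Resolve lattices $X,Y$ by complexes $P_\bullet,Q_\bullet$ of $\Delta$-filtered modules. Then $P_\bullet\bt Q_\bullet$ is a complex of lattices with $H_0=X\bt Y$. Its reduction modulo $\eps$ has $H_1=0$, since $\bt$ is exact on $\cO_\kappa$. So $X\bt Y$ has no torsion.

Consider the map $\zeta:\Hom(\one,X\bt X')\to\End(X)$ given by $\zeta(c)=(1\bt e)(c\bt1)$. By \eqref{weak}, $e_\K$ is a duality pairing of $U_\K$-modules. So $\zeta$ is bijective after inverting $\eps$. Write $\eps^m1_X=\zeta(c)$ with $m\ge0$ minimal. If $m>0$, then $c$ is nonzero modulo $\eps$, whereas $\zeta(c)$ is zero modulo $\eps$. This contradicts the rigidity of $X/\eps$. So $\zeta(c)=1_X$. The other zigzag identity holds because it holds over $\K$.
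\end{proof}

\section{Proof of Theorem \ref{A}}

We identify $(X\bt Y)_\K$ with $X_\K\otimes Y_\K$. A morphism of lattices is determined by its image over $\K$. Call a sublattice \emph{saturated} if the quotient is a lattice. We use the coproduct $e_i\mapsto e_i\otimes1+K_i\otimes e_i$, $f_i\mapsto f_i\otimes K_i^{-1}+1\otimes f_i$. All the scalars $e^{\pi i(\nu,\nu')/\tk}$ are units of $R$.

\subsection{Highest weight vectors}
Use $\iota_\lambda$ to identify $\nabla(\lambda)_\K$ with $\Delta(\lambda)_\K=V(\lambda)$. Note that $\Hom(\Delta(\lambda),\nabla(\lambda))=R\iota_\lambda$.

\begin{lemma}\label{cartan}
There are highest weight vectors $v_\lambda\in V(\lambda)$, with $v_0=1$, and morphisms
\[
j:\Delta(\lambda+\mu)\to\Delta(\lambda)\bt\Delta(\mu),\qquad \pi:\nabla(\lambda)\bt\nabla(\mu)\to\nabla(\lambda+\mu)
\]
such that $j(v_{\lambda+\mu})=v_\lambda\otimes v_\mu$ and $\pi(v_\lambda\otimes v_\mu)=v_{\lambda+\mu}$. The map $j$ is a saturated embedding, and $\pi$ is surjective.
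\end{lemma}

\begin{proof}
A product $\Delta(\lambda_1)\bt\dots\bt\Delta(\lambda_n)$ is $\Delta$-filtered, with the classical multiplicities. By Lemma~\ref{hw}(4) it contains $\Delta(\sum\lambda_i)$ as a saturated sublattice. The embedding generates a Hom module of rank one, so it is unique up to $R^\times$.

Choose the $v_{\omega_i}$ arbitrarily. Choose $v_\lambda$ so that a saturated embedding of $\Delta(\lambda)$ into a product of fundamental Weyl modules sends it to the product of the vectors $v_{\omega_i}$. The braiding permutes such products of vectors up to $R^\times$, so the order of the factors does not matter. Products and composites of saturated embeddings are saturated. This gives $j$ after rescaling by a unit.

Let $\pi$ be dual to $j:\Delta(\lambda^*+\mu^*)\to\Delta(\mu^*)\bt\Delta(\lambda^*)$. Modulo $\eps$, the kernels and cokernels of $j$, $\iota_\lambda\bt\iota_\mu$ and $\pi$ have no composition factor $L_\kappa(\lambda+\mu)$. For $j$ and $\pi$ this follows from the filtrations. For the middle map, exactness shows that they are filtered by modules $L_\kappa(\lambda')\bt L_\kappa(\mu')$ with $\lambda'+\mu'<\lambda+\mu$, and these are quotients of $\Delta_\kappa(\lambda')\bt\Delta_\kappa(\mu')$. Hence $\pi(\iota_\lambda\bt\iota_\mu)j$ is nonzero modulo $\eps$. It is therefore a unit multiple of $\iota_{\lambda+\mu}$, and we rescale $\pi$.
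\end{proof}

\subsection{The lattice functor}
Let $v_\mu^*$ be the functional on $V(\mu)$ that is $1$ on $v_\mu$ and zero on the other weight spaces. A $U_\K$-map $\varphi:V(\lambda)\to V(\mu)\otimes X_\K$ has an \emph{expectation value}
\[
\langle\varphi\rangle=(v_\mu^*\otimes1)\varphi(v_\lambda)\in(X_\K)_{\lambda-\mu}.
\]
The map $\varphi\mapsto\langle\varphi\rangle$ is injective. For fixed $X$ and $\lambda-\mu$, it is bijective when $\mu$ is sufficiently dominant. These are standard facts on singular vectors in tensor products.

For a lattice $X$ define $F(X)=\bigoplus_\nu F(X)_\nu\subset X_\K$ by
\[
F(X)_\nu=\bigcup_{\mu,\ \mu+\nu\in P^+}\big\{\langle\varphi\rangle:\ \varphi\in\Hom_\cC\big(\Delta(\mu+\nu),\nabla(\mu)\bt X\big)\big\}.
\]

\begin{prop}\label{F}
$F(X)$ is a free $R$-module of finite rank, and $\K\otimes_RF(X)=X_\K$. The functor $F$ is exact on lattices, and
\[
F(\one)=R,\qquad F(X\bt Y)=F(X)\otimes_RF(Y),\qquad F(X')=F(X)^*.
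\]
\end{prop}

\begin{proof}
\emph{Step 1: products.} Let $\varphi:\Delta(\lambda)\to\nabla(\mu)\bt X$ and $\psi:\Delta(\lambda')\to\nabla(\mu')\bt Y$. In one of the two crossings $b:X\bt\nabla(\mu')\to\nabla(\mu')\bt X$, the $R$-matrix acts on $V(\mu')$ by lowering operators. With that choice,
\[
(\pi\bt1\bt1)(1\bt b\bt1)(\varphi\bt\psi)\,j:\ \Delta(\lambda+\lambda')\to\nabla(\mu+\mu')\bt X\bt Y
\]
has expectation value a unit times $\langle\varphi\rangle\otimes\langle\psi\rangle$.

Taking $Y=\one$ and $\psi=\iota_{\mu'}$ shows that the union defining $F(X)_\nu$ is directed. So $F(X)$ is an $R$-module, and $\K\otimes_RF(X)=X_\K$ by Corollary~\ref{generic}. For general $Y$ we obtain $F(X)\otimes_RF(Y)\subset F(X\bt Y)$. Clearly $F$ is functorial and $F(\one)=R$.

\emph{Step 2: left exactness.} If $X\subset I$ is saturated, then
\begin{equation}\label{sat}
F(X)=F(I)\cap X_\K .
\end{equation}
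Indeed, let $\varphi:\Delta(\lambda)\to\nabla(\mu)\bt I$ have $\langle\varphi\rangle\in X_\K$. Its composite with the projection to $\nabla(\mu)\bt(I/X)$ has expectation value zero, and so vanishes. Hence $\varphi$ factors through $\nabla(\mu)\bt X$.

\emph{Step 3: $F(X\bt Y)\subset F(X)\otimes F(Y)$ for $\nabla$-filtered $X$.} We use the triangularity of the fusion operator of \cite{EV}. Fix a translation-invariant total order $\prec$ on $P$ refining the dominance order. Let $\varphi:\Delta(\lambda)\to Z\bt Y$ be nonzero, where $Z=\nabla(\mu)\bt X$. Let $\gamma$ be the largest weight for which $\varphi$ has a nonzero component in the $V(\gamma)$-isotypic part of $Z_\K$.

The lattice $Z$ is $\nabla$-filtered. By the dual of Lemma~\ref{hw}(4), it has saturated sublattices $Z_{\prec\gamma}\subset Z_{\preceq\gamma}$ collecting the factors $\nabla(\gamma')$ with $\gamma'\prec\gamma$ and $\gamma'\preceq\gamma$. Their quotient is $\nabla(\gamma)^{\oplus m}$. Let $p_1,\dots,p_m:Z_{\preceq\gamma}\to\nabla(\gamma)$ be the projections. By Lemma~\ref{hw}(4) there are maps $\varphi_a:\Delta(\gamma)\to Z_{\preceq\gamma}$ with $p_b\varphi_a=\delta_{ab}\iota_\gamma$.

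The map $\varphi$ factors through $Z_{\preceq\gamma}\bt Y$, because it does so over $\K$. Put
\[
\psi_a=(p_a\bt1)\varphi:\Delta(\lambda)\to\nabla(\gamma)\bt Y .
\]
Over $\K$, the difference $\varphi-\sum_a(\varphi_a\otimes1)\psi_a$ is a sum of composites
\[
V(\lambda)\xrightarrow{\ \psi'\ }V(\gamma')\otimes Y_\K\xrightarrow{\ \varphi'\otimes1\ }V(\mu)\otimes X_\K\otimes Y_\K
\]
with $\gamma'\prec\gamma$. For any $\gamma'$, the expectation value of such a composite is $\langle\varphi'\rangle\otimes\langle\psi'\rangle$ plus terms whose $X$-weight is less than $\gamma'-\mu$. Hence
\[
\langle\varphi\rangle=\sum_a\langle\varphi_a\rangle\otimes\langle\psi_a\rangle+(\text{terms of $X$-weight}\prec\gamma-\mu).
\]
The displayed sum lies in $F(X)\otimes F(Y)$. It is nonzero, because the $\langle\varphi_a\rangle$ are independent and some $\psi_a$ is nonzero. Subtracting it leaves an element of $F(X\bt Y)$ whose largest $X$-weight is smaller. Since $X_\K$ has finitely many weights, induction finishes the step.

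\emph{Step 4: conclusion.} Any lattice $X$ is a saturated sublattice of a $\nabla$-filtered lattice $I$: dualize a surjection onto $X'$ from a $\Delta$-filtered module. The $R$-module $F(Y)$ is torsion-free, hence flat. By Steps 2 and 3,
\[
F(X\bt Y)=\big(F(I)\otimes F(Y)\big)\cap(X_\K\otimes Y_\K)=F(X)\otimes F(Y).
\]
So $F$ is monoidal. It therefore takes the dual pair $X,X'$ to a dual pair of $R$-modules, and these must be free of finite rank. Finally, $F$ takes saturated embeddings to saturated embeddings by \eqref{sat}. By duality it takes surjections to surjections.
\end{proof}

Every object of $\cC$ is a quotient $X_0/X_1$ of lattices. So the exact category of lattices has the same bounded derived category as $\cC$, and $F$ extends to $\cC$ by $F(X_0/X_1)=F(X_0)/F(X_1)$. The extension is exact because $F(X_1)\to F(X_0)$ is always injective. It is monoidal by right exactness.

\subsection{Divided powers}

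\begin{lemma}\label{extremal}
We have $F(\Delta(\lambda))_\lambda=F(\nabla(\lambda))_\lambda=Rv_\lambda$. Moreover $F(\Delta(\lambda))_{w\lambda}=F(\nabla(\lambda))_{w\lambda}$ for every $w$ in the Weyl group.
\end{lemma}

\begin{proof}
Taking $\mu=0$ in the definition shows $v_\lambda\in F(\Delta(\lambda))\subset F(\nabla(\lambda))$. For any $\varphi:\Delta(\mu+\lambda)\to\nabla(\mu)\bt\nabla(\lambda)$ we have $\pi\varphi\in R\iota_{\mu+\lambda}$. So $\langle\varphi\rangle\in Rv_\lambda$.

The torsion object $N=\nabla(\lambda)/\Delta(\lambda)$ has finite length. By Lemma~\ref{hw}(1), its class is an integral combination of the classes $[\Delta_\kappa(\gamma)]$. The space $F(\Delta_\kappa(\gamma))=F(\Delta(\gamma))/\eps$ has the character of $V(\gamma)$. So the function $\nu\mapsto\operatorname{length}F(N)_\nu$ is invariant under the Weyl group. It vanishes at $\lambda$, and hence at $w\lambda$.
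\end{proof}

The weight space of $V(\omega_i)$ of weight $s_i\omega_i=\omega_i-\alpha_i$ is spanned by $f_iv_{\omega_i}$. For $c_i\in\K^\times$, replacing $(e_i,f_i)$ by $(c_i^{-1}e_i,c_if_i)$ preserves the relations, the coproduct and the $R$-matrix. By Lemma~\ref{extremal} we may therefore assume
\begin{equation}\label{norm}
F(\Delta(\omega_i))_{\omega_i-\alpha_i}=F(\nabla(\omega_i))_{\omega_i-\alpha_i}=R\,f_iv_{\omega_i}.
\end{equation}

\begin{prop}\label{divided}
For every lattice $X$, the operators $e_i^{(n)}$ and $f_i^{(n)}$ preserve $F(X)$.
\end{prop}

\begin{proof}
We first show that
\begin{equation}\label{two}
f_i^{(n)}v_\lambda\in F(\Delta(\lambda)),\qquad v_\mu^*\big(e_i^{(n)}F(\nabla(\mu))\big)\subset R.
\end{equation}
Use the maps $j$ to embed $\Delta(\lambda)$ in a product of fundamental Weyl modules. The image of $f_i^{(n)}v_\lambda$ is an $R$-combination of pure tensors whose factors are $v_{\omega_l}$ or $f_iv_{\omega_i}$. By \eqref{norm} and \eqref{sat}, the first claim follows.

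The maps $\pi$ give a surjection from a product of the lattices $F(\nabla(\omega_l))$ onto $F(\nabla(\mu))$. The pullback of $v_\mu^*e_i^{(n)}$ is an $R$-combination of pure tensors whose factors are $v_{\omega_l}^*$ or $v_{\omega_i}^*e_i$. These take values in $R$, by Lemma~\ref{extremal}, by \eqref{norm}, and because $e_if_iv_{\omega_i}=v_{\omega_i}$. This proves the second claim.

Now let $y=\langle\varphi\rangle$ with $\varphi:\Delta(\lambda)\to\nabla(\mu)\bt X$. The map $\varphi$ sends $F(\Delta(\lambda))$ into $F(\nabla(\mu))\otimes F(X)$. Since $v_\mu^*f_i=0$,
\[
f_i^{(n)}y=(v_\mu^*\otimes1)\,\varphi\big(f_i^{(n)}v_\lambda\big)\in F(X).
\]
The vector $s=\varphi(v_\lambda)$ is singular, so $(1\otimes e_i)s=-(K_i^{-1}e_i\otimes1)s$. Hence $e_i^{(n)}y$ is a unit multiple of $(v_\mu^*e_i^{(n)}\otimes1)s$. This lies in $F(X)$ by \eqref{two}.
\end{proof}

Thus $F$ is an exact braided monoidal functor from $\cC$ to $P$-graded modules over Lusztig's form $U_R$. Let $U_R^-$ be the subalgebra generated by the $f_i^{(n)}$.

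\begin{lemma}\label{weyl}
$F(\Delta(\lambda))=U_R^-v_\lambda$.
\end{lemma}

\begin{proof}
By (Q3), choose $\mu\in P^+$ such that $\Delta_q(\sigma)$ is simple, where $\sigma=\mu+\lambda$. The inclusion $U_R^-v_\sigma\subset F(\Delta(\sigma))$ reduces to a map $\Delta_q(\sigma)\to F(\Delta(\sigma))/\eps$. This map is nonzero on $v_\sigma$, so it is injective. It is bijective by dimension. Hence $F(\Delta(\sigma))=U_R^-v_\sigma$.

Let $p:\nabla(\mu)'\bt\Delta(\sigma)\to\Delta(\lambda)$ be adjoint to $(\iota_\mu\bt1)j$, and put $A=F(\nabla(\mu))^*$. Then $p(\xi\otimes v_\sigma)=\xi(v_\mu)v_\lambda$ for $\xi\in A$. So $p(A\otimes v_\sigma)=Rv_\lambda$, and $F(\operatorname{coker}p)_\lambda=0$. Every nonzero quotient of $\Delta(\lambda)$ surjects onto $L_\kappa(\lambda)$, and $F(L_\kappa(\lambda))_\lambda\ne0$ by Lemma~\ref{hw}(1). Hence $p$ is surjective.

The coproduct formula gives $A\otimes U_R^-v_\sigma=U_R^-(A\otimes v_\sigma)$. Since $F$ is exact,
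\[
F(\Delta(\lambda))=p\big(A\otimes U_R^-v_\sigma\big)=U_R^-\,p(A\otimes v_\sigma)=U_R^-v_\lambda.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Restrict $F$ to the objects killed by $\eps$. This gives an exact braided monoidal functor $F_\kappa:\cO_\kappa\to\Rep U_q$. By Lemma~\ref{weyl} it sends $\Delta_\kappa(\lambda)$ to $\Delta_q(\lambda)$. By duality it sends $\nabla_\kappa(\lambda)$ to $\nabla_q(\lambda)$. By Lemma~\ref{extremal} it does not kill the reduction of $\iota_\lambda$.

By Lemma~\ref{hw}(2) and (Q2), $F_\kappa$ is therefore bijective on all groups $\Ext^i(\Delta,\nabla)$. In each category the standard objects generate the bounded derived category, and so do the costandard objects. So $F_\kappa$ induces an equivalence of bounded derived categories. Being exact, it is itself an equivalence.
\end{proof}

\section{Opposite levels}

From now on $\kappa\in\Q_{>0}$, and we work over $\C$. We use the following properties of $\cD=\bigoplus_{n\ge0}\cD_n$; see \cite{AG} and \cite[\S3]{Z1}.

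\begin{enumerate}
\item[(D1)] $\cD$ contains commuting affine vertex algebras of shifted levels $\kappa$ and $-\kappa$. The sum of their Sugawara vectors is a conformal vector that gives the grading.
\item[(D2)] $\cD_0=\C[G]$, and the $(-1)$-product on $\cD_0$ is the product of functions.
\item[(D3)] $\cD$ contains the regular functions on $G[[t]]$, on which the two copies of $\g[t]$ act by left and right translation. For either action of $\hat\g$, the module $\cD$ is induced from this subspace.
\end{enumerate}

By (D3), for either action $\cD$ is a direct sum of copies of the regular representation of $G[[t]]$, so it is injective over $G[[t]]$. Frobenius reciprocity gives
\[
\Delta_{\mp\kappa}(\lambda)^\dagger=\Delta_{\pm\kappa}(\lambda^*),\qquad\Ext^1(\Delta_{\mp\kappa}(\lambda),\cD)=0 .
\]
Hence $\dagger$ is exact on the categories $\cO_{\mp\kappa}^\Delta$ of $\Delta$-filtered modules. The canonical map $M\to M^{\dagger\dagger}$ is invertible for Weyl modules, as one sees on tops. It is therefore invertible for all $\Delta$-filtered $M$. So $\dagger$ is an anti-equivalence of exact categories between $\cO_{-\kappa}^\Delta$ and $\cO_\kappa^\Delta$. This is Arkhipov's duality \cite{Ar,So}. We show that it respects fusion.

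\begin{prop}\label{dagger}
There are unique natural isomorphisms $\theta:M^\dagger\bt N^\dagger\to(M\bt N)^\dagger$ satisfying \eqref{vertex}. They make $\dagger$ monoidal, and they identify $\beta_{M^\dagger,N^\dagger}$ with $(\beta_{M,N}^{-1})^\dagger$.
\end{prop}

\begin{proof}
\emph{Construction.} Consider the map
\[
(M^\dagger\otimes N^\dagger)\otimes(M\otimes N)\to\prod_l\cD_l,\qquad(a\otimes b)\otimes(m\otimes n)\mapsto Y(a(m),1)\,b(n).
\]
By the Jacobi identity it is equivariant for both actions of $\Gamma$. If either argument lies in the image of $\fn^j$, the value lies in $\prod_{l\ge j}\cD_l$. By Lemma~\ref{fusion}, the map extends continuously to the completions. It then restricts to a $\hat\g\oplus\hat\g$-map
\[
(M^\dagger\bt N^\dagger)\otimes(M\bt N)\to\prod_l\cD_l .
\]
This map commutes with both Sugawara operators $L_0$, so by (D1) it takes values in $\cD$. That defines $\theta$, and \eqref{vertex} holds at $z=1$. Conjugation by $z^{L_0}$ gives \eqref{vertex} for every value of $\log z$. The coefficients of $\cY$ span the fusion product. So projecting \eqref{vertex} to the joint generalized eigenspaces of the two operators $L_0$ shows that $\theta$ is unique, and hence natural.

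\emph{Invertibility.} Both sides are exact in $M$ and $N$, so we may assume these are Weyl modules. Let $\tau:\cD\to\C$ be projection to $\cD_0$ followed by evaluation at $1\in G$. It kills the images of both copies of $\fa$. So it induces a pairing of $\overline{(M\bt N)^\dagger}$ with $\overline{M\bt N}$. For top vectors, (D2) gives
\[
\tau\big(Y(a(m),1)\,b(n)\big)=\tau(a(m))\,\tau(b(n)).
\]
By Lemma~\ref{fusion}, the pulled-back pairing of $\overline{M^\dagger\bt N^\dagger}$ with $\overline{M\bt N}$ is therefore the product of the two perfect pairings of tops. So $\overline\theta$ is injective. Its source and target both have dimension $\dim\overline M\dim\overline N$. Hence $\overline\theta$ and $\theta$ are invertible.

\emph{Coherence.} Let $a_i\in M_i^\dagger$, $m_i\in M_i$ and $u_i=a_i(m_i)$. Apply \eqref{vertex} twice. Then $\theta(1\bt\theta)$ pairs the products
\[
\cY(a_1,1)\cY(a_2,z)a_3\quad\text{and}\quad\cY(m_1,1)\cY(m_2,z)m_3
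\]
to $Y(u_1,1)Y(u_2,z)u_3$. Similarly $\theta(\theta\bt1)$ pairs the two iterates to $Y(Y(u_1,1-z)u_2,z)u_3$. In each bidegree these statements involve only products of absolutely convergent series in finite-dimensional spaces, so the terms may be regrouped.

By associativity in $\cD$, the two results agree for $\frac12<z<1$. By Proposition~\ref{assoc} and its proof, the associators carry products to iterates, and the homogeneous components of products span. So $\theta$ is compatible with the associators.

In the same way, the skew-symmetry $Y(u,z)v=e^{zL_{-1}}Y(v,-z)u$ gives
\[
(\beta_{M,N})^\dagger\circ\theta\circ\beta_{M^\dagger,N^\dagger}=\theta .
\]
The unit isomorphism comes from the vertex algebra map $\Delta_\kappa(0)\otimes\Delta_{-\kappa}(0)\to\cD$. The vacuum axioms give the unit constraints.
\end{proof}

There is a parallel duality for quantum groups. For $X\in\Rep U_{q^{-1}}$, give the dual space $X^*$ the opposite weights, and let $e_i^{(n)},f_i^{(n)}$ act by their transposes. The relations and the coproduct formulas show that $X^*\in\Rep U_q$ and $(X\otimes Y)^*=X^*\otimes Y^*$. The uniqueness of the quasi-$R$-matrix \cite{Lu1} gives $\beta_{X^*,Y^*}=(\beta_{X,Y}^{-1})^*$. This anti-equivalence sends $\Delta_{q^{-1}}(\lambda^*)$ to $\nabla_q(\lambda)$.

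Combine it with Proposition~\ref{dagger} and with Theorem~\ref{A} at $-\kappa$. We find that
\begin{equation}\label{Fpos}
F_\kappa(M^\dagger):=F_{-\kappa}(M)^*
\end{equation}
is a braided equivalence of exact categories from $\cO_\kappa^\Delta$ to the $\nabla$-filtered $U_q$-modules. It sends $\Delta_\kappa(\lambda)$ to $\nabla_q(\lambda)$.

\section{Proofs of Theorems \ref{B}, \ref{C} and \ref{D}}

Let $\widetilde\cO_\kappa$ be the category of modules that are unions of objects of $\cO_\kappa$. For $T\in\Tilt U_q$, let $P_T\in\cO_\kappa^\Delta$ correspond to $T$ under \eqref{Fpos}.

\begin{proof}[Proof of Theorem \ref{B}]
We first show that $P_T$ is projective in $\widetilde\cO_\kappa$. Given a surjection $M\to P_T$, choose a $\Delta$-filtered $N$ and a map $N\to M$ such that $N\to P_T$ is surjective. Since $P_T$ is free over $U(\fa)$, the kernel of $N\to P_T$ is a graded $U(\fa)$-summand of $N$. It is thus finitely generated and free, hence $\Delta$-filtered. Now $\Ext^1(T,-)$ vanishes on $\nabla$-filtered modules. So $N\to P_T$ splits, and then so does $M\to P_T$.

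By (Q2), every $\Delta$-filtered module is a quotient of some $P_T$. Hence so is every object of $\cO_\kappa$. Thus the $P_T$ are all the projectives of $\cO_\kappa$, and there are enough of them. They are rigid because tilting modules are. Conversely, if $X$ is rigid with dual $X^\vee$, then $\Hom(X,-)=\Hom(\Delta_\kappa(0),-\bt X^\vee)$. This functor preserves surjections because the unit is projective.

Extend $F_\kappa$ from the projectives to a colimit-preserving functor on $\widetilde\cO_\kappa$:
\[
F_\kappa(M)=\int^{T\in\Tilt U_q}\Hom(P_T,M)\otimes T .
\]
Projective presentations show that this agrees with \eqref{Fpos} on $\cO_\kappa^\Delta$, and that it is a braided monoidal functor $\cO_\kappa\to\Rep U_q$.

A projective $Q\in\Rep U_q$ is tilting by (Q3), so $\Hom(Q,F_\kappa(M))=\Hom(P_Q,M)$. This is exact in $M$. As $\Rep U_q$ has enough projectives, $F_\kappa$ is exact. It is essentially surjective because every object of $\Rep U_q$ is the cokernel of a map of tilting modules.
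\end{proof}

The next proof compares submodules of the unit with tensor ideals, an idea due to Coulembier \cite{Co}. Recall that $\overline{\Tilt}\,U_q$ is semisimple, and that its simple objects are the $T_q(\lambda)$ of nonzero quantum dimension \cite{EO}.

\begin{proof}[Proof of Theorem \ref{C}]
Let $V=\Delta_\kappa(0)$ and let $J$ be its maximal proper submodule, so that $L=V/J=L_k(\g)$. The unit property and right exactness give $L\bt M=M/JM$, the largest quotient of $M$ that is an $L$-module. In particular $L\bt L=L$. So $\cO(L)$ is closed under $\bt$, has unit $L$, and $M\mapsto M/JM$ is a braided monoidal functor to it. We obtain a braided monoidal functor
\[
H:\Tilt U_q\to\cO(L),\qquad H(T)=P_T/JP_T .
\]
It is full because each $P_T$ is projective.

The morphisms killed by $H$ form a tensor ideal. In a rigid category, a tensor ideal is determined by the morphisms to the unit that it contains. A morphism $f:P_T\to V$ is killed if and only if its image lies in $J$, that is, if and only if it is not surjective. Since $V$ is projective and $\End V=\C$, this holds if and only if $fg=0$ for all $g:V\to P_T$. That is the condition that $f$ be negligible. Hence $H$ induces a fully faithful functor $\overline{\Tilt}\,U_q\to\cO(L)$.

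Every object of $\cO(L)$ is a quotient of some $H(T)$. Suppose $H(T_q(\lambda))\ne0$. Any nonzero submodule of it receives a nonzero map from some $H(T_q(\mu))$. By full faithfulness and semisimplicity, the resulting map to $H(T_q(\lambda))$ is an isomorphism. So $H(T_q(\lambda))$ is simple. Thus every object of $\cO(L)$ is a finite direct sum of such modules, and we have an equivalence.

Finally, $P_{T_q(\lambda)}$ is projective with local endomorphism ring, and it surjects onto $\Delta_\kappa(\lambda)$. So $L_\kappa(\lambda)$ is its only simple quotient. Hence $H(T_q(\lambda))$ equals $L_\kappa(\lambda)$ if that is an $L$-module, and is zero otherwise.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
By Theorem~\ref{B} and \eqref{Fpos}, the projectives of $\cO_\kappa$ are the modules $N^\dagger$ with $N\in\cO_{-\kappa}$ tilting. The functors $\Hom(N^\dagger,-)$ on $\widetilde\cO_\kappa$ preserve colimits and together detect isomorphisms. Apply one of them to the evaluation map $\int^MM^\dagger\otimes M\to\cD$. The result is the canonical map
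\[
\int^M\Hom(M,N)\otimes M=N\longrightarrow N^{\dagger\dagger},
\]
which is invertible. This proves the first assertion. Formula \eqref{vertex} is Proposition~\ref{dagger}.

Now apply $F_\kappa$ and $F_{-\kappa}$, extended to colimits, to the two commuting actions. By \eqref{Fpos}, $\cD$ becomes $\int^{T\in\Tilt U_q}T\otimes T^*$. Since \eqref{Fpos} is an identity of monoidal functors, the multiplication given by $\theta$ becomes
\[
(T\otimes T^*)\otimes(S\otimes S^*)\cong(T\otimes S)\otimes(T\otimes S)^* .
\]
This is the product of matrix coefficients. So we have a map of algebras and bimodules
\[
\int^{T\in\Tilt U_q}T\otimes T^*\longrightarrow\int^{X\in\Rep U_q}X\otimes X^*=\C_q[G].
\]
For projective $Q\in\Rep U_q$, which is tilting by (Q3), the functor $\Hom(Q,-)$ turns this map into the identity of $Q^*$. Hence it is an isomorphism.
\end{proof}

\end{document}
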